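\documentclass[prb,onecolumn]{revtex4}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sl@}{}
\newcommand{\rl}{\sqrt{\lambda}\,}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Complete Superfluidity to All Orders in a Weakly Coupled Bose Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The superfluid density of a Bose gas in its ground state is measured by the
energy needed to twist the boundary conditions. Lieb, Seiringer and Yngvason
proved that it equals the total density in the Gross-Pitaevskii limit, and
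asked whether this persists at fixed density, where the condensate is
depleted. We consider a three-dimensional gas with a smooth repulsive
potential of positive type, at coupling $\lambda$ and density $1/\lambda$, in
the thermodynamic limit. We prove that the normal fraction is smaller than
every power of $\lambda$, although a fraction at least $c\lambda$ of the
particles lies outside the condensate.
\end{abstract}

\maketitle

\section{Introduction}

In the two-fluid picture the density $\rho$ of a quantum liquid has a
superfluid part $\rho_{\rm s}$ and a normal part, and only the latter is
dragged along by moving walls. For $N$ bosons in a periodic box of side $L$
this leads to a definition in terms of energies \cite{HM,LSY}. Let
$E(\varphi)$ be the ground state energy when the boundary condition in one
direction is twisted by a phase $\varphi$. In units $\hbar=2m=1$,
\begin{equation}\label{def}
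\frac{E(\varphi)-E(0)}N\simeq\frac{\rho_{\rm s}}\rho\,\frac{\varphi^2}{L^2}
\qquad\text{for small }\varphi .
\end{equation}
The range of $\varphi$ must not shrink as $N$ grows. At fixed $N$ the second
derivative at $\varphi=0$ gives $\rho_{\rm s}=\rho$ for every translation
invariant system, even for a crystal.

Superfluidity in this sense differs from Bose-Einstein condensation (BEC).
Interactions push particles out of the condensate, but a homogeneous liquid is
expected to remain entirely superfluid at zero temperature. Leggett's
argument for this \cite{Leg} assumes that translation invariance is not
spontaneously broken. Lieb, Seiringer and Yngvason \cite{LSY} proved
$\rho_{\rm s}=\rho$ in the Gross-Pitaevskii limit, in which $Na/L$ is fixed,
$a$ being the scattering length. The depletion vanishes in that limit. They
left as an open problem complete superfluidity at fixed $\rho a^3$, where a
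depletion of order $(\rho a^3)^{1/2}$ is expected.

Much has been learned since. The excitation spectrum is known in the
Gross-Pitaevskii limit \cite{BBCS}, the Lee-Huang-Yang correction has been
established as a lower bound at fixed density \cite{FS}, and BEC has been
extended to larger boxes \cite{Fou,Jun}. Recent preprints of OpenAI prove BEC
\cite{OA1,OA2} and Bogoliubov's depletion formula \cite{OA3} in the
thermodynamic limit. These results do not determine $\rho_{\rm s}$. The total
energy in (\ref{def}) is of order $L$, far below the error in any expansion of
the extensive energy, and the twisted wave function is not positive.

We study the weak coupling regime \cite{CDZ,GS}, taking the thermodynamic
limit first. We prove that the normal fraction vanishes to all orders in the
coupling, while the depletion does not vanish even to first order. For these
potentials this answers the question of \cite{LSY} up to corrections that no
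order of perturbation theory can see.

\section{Setting and Main Results}

Let $v\geq0$ be an even, smooth function supported in the unit ball of
$\mathbb R^3$, with $\hat v\geq0$ and $\mu=\hat v(0)>0$. On the torus of side
$L$ we consider $N$ bosons with the Hamiltonian
\begin{equation}\label{ham}
H=-\sum_{j=1}^N\Delta_j+V,\qquad V=\lambda\sum_{i<j}v(x_i-x_j),\qquad
\frac N{L^3}=\frac1\lambda .
\end{equation}
Other ranges, and densities ${\rm const.}/\lambda$, are obtained by rescaling.
Here $a\simeq\lambda\mu/8\pi$, so $(\rho a^3)^{1/2}$ is of order $\lambda$,
while $Na/L$ grows like $L^2$. Let $E_0$ be the ground state energy of $H$,
and $f_0$ the fraction of particles with zero momentum in the ground state.
With $P_z$ the $z$ component of the total momentum, $E(\varphi)$ is the ground
state energy of
\begin{equation}\label{twist}
H(\varphi)=H+2\varphi P_z/L+N\varphi^2/L^2 .
\end{equation}

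\begin{thm}[Superfluidity to all orders]\label{T1}
For every $M$ there is $\lambda_0>0$ with the following property. For each
$\lambda<\lambda_0$ there are $\varphi_0>0$ and $N_0$ such that, for all
$N\geq N_0$ and $|\varphi|\leq\varphi_0$,
\begin{equation}\label{main}
(1-\lambda^M)\,\frac{\varphi^2}{L^2}\leq\frac{E(\varphi)-E_0}N
\leq\frac{\varphi^2}{L^2} .
\end{equation}
Moreover $f_0\leq1-c\lambda$, where $c>0$ depends only on $v$.
\end{thm}

{\it Remarks.} 1. By (\ref{def}), this says that
$\rho_{\rm s}/\rho=1-O(\lambda^\infty)$. In particular $\rho_{\rm s}$ is
strictly larger than the condensate density.

2. The theorem of \cite{LSY} allows hard cores and all $|\varphi|\leq\pi$, but
needs $\rho a^3\to0$ as $N\to\infty$. Theorem~\ref{T1} keeps $\rho a^3$ fixed,
but needs soft potentials and small twists. We do not prove that the normal
fraction is exactly zero.

\bigskip
Eq.~(\ref{main}) follows from a bound on the momentum of low-lying states.

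\begin{thm}[Momentum of low-lying states]\label{T2}
For every $M$ and all sufficiently small $\lambda$ there are $\varepsilon_0>0$
and $N_0$ with the following property. If $N\geq N_0$ and $\Phi$ is a joint
eigenfunction of $H$ and the total momentum, with eigenvalues $E_0+D$ and
$\mathbf p$, and if $D\leq\varepsilon_0L$, then $p_z^2\leq\lambda^MND$.
\end{thm}

The bound $p_z^2\leq ND$ holds for all states, by the ground state
representation. It is attained by boosts of the ground state, for which
$D\geq4\pi^2L/\lambda$.

\section{Proofs}

We first describe the strategy. The momentum of $\Phi$ is the pairing of its
current with the uniform translation of all particles. We compare this
translation with another flow on configuration space, made of cyclic
exchanges of particles around the torus.

The local part of the proof (Lemmas~\ref{L1}--\ref{L4}) shows that the current
pairs with any polynomial flow as it does with the mean of that flow. It uses
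an expansion of Jastrow-Feenberg type \cite{Fee}, and is an approximate
version of Varadhan's decomposition of closed forms \cite{Var}.

The global part (Lemmas~\ref{L5}--\ref{L8}) shows that the pairing with the
exchange flow is tiny, by Bose symmetry, and that this flow is nearly
polynomial. The idea of resampling short pieces of world lines and passing
particles along random routes, with detours around bad regions, is taken from
the proofs of BEC in \cite{OA1,OA2}. It builds on \cite{BPP,PS}. Here the
routes are closed, and are confined to tubes so thin that almost none of them
contains an excitation.

\medskip
{\it Notation.} Constants may depend on $v$ and on exponents fixed earlier,
but not on $\lambda$ or $N$. We write $a\prec b$ for
$a\leq Cb|\log\lambda|^C$, and identify symbols with convolution operators.
Put
\begin{equation}
\xi=\lambda^{-1/2}\Big(\lambda\sum_j\delta_{x_j}-1\Big),\qquad
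\eta=(1-\Delta)^{-3}\xi,\qquad \varrho=1+\rl\eta,\qquad h=\lambda^{-1/10}.
\end{equation}
The kernel $\cG$ of $(1-\Delta)^{-3}$ is a multiple of $(1+|x|)e^{-|x|}$.
Hence $|\nabla\varrho|\leq\varrho$, and a unit ball around $x$ contains at
most $C\varrho(x)/\lambda$ particles. Fix a smooth odd $\chi$ with
$\chi(s)=s$ on $[-1,1]$, $|\chi|\leq2$ and $0\leq\chi'\leq1$. Let
$\chi_t(s)=t\chi(s/t)$ and $\bar\eta=\chi_h(\eta)$.

Let $A\geq0$ be normalized, symmetric and translation invariant. We write $\E$
for expectation in $A^2$, and $b_j=\lambda^{-1/2}\nabla_j\log A$. For a
translation covariant vector field $W(x)$ depending on $\xi$, integration by
parts gives
\begin{gather}
\langle A,HA\rangle=L^3\Big(\frac\mu{2\lambda}-\frac{v(0)}2
+\E|b_1-W(x_1)|^2\Big)+\E\,\cH(W),\label{square}\\
\cH(W)=\tfrac12\langle\xi,v\xi\rangle-\int\xi\,\dv W
-\int(1+\rl\xi)\big(|W|^2+\tr W\big),\nonumber
\end{gather}
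where $\tr W(x)=\nabla_y\cdot\delta W(x)/\delta\xi(y)|_{y=x}$. We shall often
pass from a fixed point to the position of a particle. If $f,g\geq0$ are
covariant and $f\leq\min(B,k*g)$, the bound on particle numbers gives
\begin{equation}\label{palm}
\E f(x_1)\leq C\|k^*\|_1\,\E g(0)+CB\,\E\big[|\eta|1_{|\eta|>h}\big](0),
\end{equation}
where $k^*(y)=\sup_{|y'-y|\leq2}k(y')$.

Fix $K\geq3$, put $\kappa=\lambda^K$, and define
\begin{equation}
\omega=\sqrt{(k^2+\kappa)^2+2k^2\hat v}-\kappa,\qquad
\hat u=\frac{\hat v}{\omega+k^2+2\kappa}.
\end{equation}
Then $\omega=k^2(1+2\hat u)$ and
$\frac12\hat v=k^2(\hat u+\hat u^2)+\kappa\hat u$. Also
$(\omega+\kappa)^{-1}\leq C(\hat u+1)$. For $|k|\leq1$ the function
$\omega+\kappa$ is comparable to $|k|+\kappa$, and each derivative costs a
factor $(|k|+\kappa)^{-1}$. Split the momenta into the ball $|k|\leq\kappa$
and dyadic shells, and rescale each piece. In $L^1$ with any weight
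$(1+\kappa|y|)^p$, this gives
\begin{equation}\label{ker}
\|\partial^\beta\nabla u\|\prec1,\qquad
\|e^{-t\omega}\|\prec(1+\kappa t)^C,\qquad
\|\nabla e^{-t\omega}\|\prec\frac{(1+\kappa t)^C}{\max(t,\sqrt t)} .
\end{equation}
For $\Delta u$ the shells are summable, so $\|\Delta u\|_1\leq C$ with no
logarithm.

A {\it field of degree $n$} is a function
$O(x)=\int k(y_1,\dots,y_n)\prod_a\xi(x-y_a)\,dy$. For $0<\ell\leq1$ we write
$O\prec_\ell B$ if, for all $\beta$ and $p$,
\[
\ell^{|\beta|}\int(1+\kappa|y|)^p\,|\partial^\beta k|\,dy\prec B .
\]
We omit the index when $\ell=1$. By $O[\theta]$ we mean $O$ evaluated at
$\xi=(1-\Delta)^3\theta$, so that
$|O[\theta]|\prec B(\ell^{-6}\|\theta\|_\infty)^n$. A product of fields is a
field. The functional $\int\xi\,O$ is the integral of a field with the same
bounds. A prime on a functional denotes $\delta/\delta\xi(x)$.

\begin{lem}[Approximate ground state]\label{L1}
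There is a polynomial functional $\U$ for which
$\W=-\nabla\U'=\sum_j\W_j$, where $\W_0=-\nabla u\,\xi$ and
$\W_j\prec\lambda^{j/2}$ has degree at most $j+1$, and there is a number
$e_*=-\Delta u(0)+O(\lambda^{1/3})$, such that the following holds. Let
$\delta>0$ be fixed, $\lambda$ small and $\kappa L\geq\lambda^{-\delta}$. If
$\xi=(1-\Delta)^3\theta$ with $|\theta|\leq2h^2$, then
\begin{align}
\big|\cH(\W)-e_*L^3-\kappa\langle\xi,u\xi\rangle\big|
&\leq\tfrac14\kappa\langle\xi,u\xi\rangle+\big|{\textstyle\int}\theta\big|
+\kappa h^5L^3,\label{H1}\\
\big|\U-\tfrac12\langle\xi,u\xi\rangle\big|
&\leq\tfrac14\langle\xi,u\xi\rangle+h^5L^3 .\label{H2}
\end{align}
\end{lem}

\begin{proof}
The periodic images in $\tr$ contribute fields $\prec(\kappa L)^{-p}$ for
every $p$, and can be ignored. Up to a multiple of $\int\xi$,
\[
\cH(\W_0)=\kappa\langle\xi,u\xi\rangle-L^3\Delta u(0)-\rl\int\xi\,|\W_0|^2 .
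\]
Say that $\int O$ has order $j$ if $O\prec\lambda^{j/2}$. Given an unwanted
term of order $j\geq1$ and degree $2\leq n\leq j+2$, add to $\U$ the
functional
\[
G=\int_0^{1/\kappa}dt\int O[e^{-t\omega}\theta].
\]
By (\ref{ker}), $\nabla G'\prec\lambda^{j/2}$. The change of $\cH$ contains
$\int\xi\Delta G'+2\int\W_0\cdot\nabla G'=-\int\xi\,\omega G'$, which turns
$\int O[\theta]$ into $\int O[e^{-\omega/\kappa}\theta]$. It also contains
$\int\tr\nabla G'$, of order $j$ and degree $n-2$. All other new terms have an
order $j'>j$ and degree at most $j'+2$.

Since $\rl h^2=\lambda^{3/10}$, after finitely many steps the untreated terms
of degree at least two are below $\kappa L^3$. The terms of degree zero define
$e_*$, and those of degree one are small multiples of $\int\theta$. By
H\"older's inequality,
$|\int O[e^{-t\omega}\theta]|\prec\lambda^{3/10}\|e^{-t\omega}\theta\|_2^2$
for the treated terms. Both bounds now follow from
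\begin{equation}\label{ir}
\kappa^{-1}e^{-2\omega/\kappa}\leq\int_0^{1/\kappa}e^{-2t\omega}dt
\leq C(\hat u+1).
\end{equation}
\end{proof}

\begin{lem}[Structure of low-energy states]\label{L2}
For small $\lambda$ and large $L$, the number $E_0/L^3$ differs from
$\mu/2\lambda-v(0)/2+e_*$ by at most $\lambda^{-2}\kappa$. If
$\langle A,(H-E_0)A\rangle=\mathsf eL^3$, then
\begin{equation}\label{struct}
\E\big|b_1-\W[\bar\eta](x_1)\big|^2+\E\big(e^{-\omega/\kappa}\bar\eta\big)^2(0)
+\E\big[|\eta|1_{|\eta|>h}\big](0)\leq\lambda^{-2}(\kappa+\mathsf e).
\end{equation}
\end{lem}

\begin{proof}
{\it Upper bound.} Choose $m$ large depending on $K$, and then
$\delta\ll m^{-2}$. In this proof $C_K$ does not depend on $m$. We first work
on a torus of side $L_0\simeq\lambda^{-\delta}/\kappa$. Put
\[
t_*=\lambda^{-3\delta}/\kappa,\qquad\eta_t=e^{-t\omega}\eta,\qquad
G=\int_0^{t_*}\|\eta_t\|_{2m}^{2m}\,dt .
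\]
Since $t_*\omega\geq c\lambda^{-\delta}$ on nonzero modes, $|\eta_{t_*}|\leq1$.
The function $\eta_t(x)$ has Lipschitz constant at most $\lambda^{-C_K}$ in
$(t,x)$. Therefore $G\leq h^{2m}$ implies $|\eta|\leq h^2$.

Let $\mathcal L=\sum_j(\Delta_j-2\nabla_j\U\cdot\nabla_j)$. Then
\[
\mathcal LG=-\int\xi\,\omega G'+2\int\big(\W-\W_0+\rl\xi\W\big)\cdot\nabla G'
+\int(1+\rl\xi)\tr\nabla G' .
\]
The first term equals $\|\eta_{t_*}\|_{2m}^{2m}-\|\eta\|_{2m}^{2m}$. On
$\{G\leq h^{2m}\}$ the function $(1-\Delta)^{-3}(\W-\W_0+\rl\xi\W)$ is bounded
by one. By (\ref{ker}), the last two terms are then
$\prec\lambda^{-Cm\delta}\int(1+|\eta|^{2m-1})$. Hence
$\mathcal LG\leq-\frac12\|\eta\|_{2m}^{2m}+L_0^3/\lambda$ on this set.

The divergence theorem gives
$\int_{G\leq h^{2m}}e^{-2\U}\mathcal LG\geq0$. So the mean of $G$ in the
measure $e^{-2\U}$, conditioned on $G\leq h^{2m}$, is at most
$\lambda^{-C_K}$. Take the trial function $\vartheta(G/h^{2m})e^{-\U}$, where
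$\vartheta$ is smooth, equal to $1$ below $\frac12$ and to $0$ above $1$. By
Markov's inequality the localization error is at most $\lambda^{-C_K}h^{-2m}$,
which is less than $\kappa$.

Under the uniform measure, $G\leq h^{2m}/2$ and
$\langle\xi,u\xi\rangle\leq CL_0^3$ hold with probability at least $\frac12$.
By (\ref{H2}) and Jensen's inequality, the mean of $\langle\xi,u\xi\rangle$ in
the trial state is therefore at most $Ch^5L_0^3$. By (\ref{H1}), its energy
density is at most $\mu/2\lambda-v(0)/2+e_*+C\kappa h^5$.

To reach large $L$, multiply the trial function by $\prod_jg(x_j)$, where $g$
is supported in a cube of side $L_0+1$ and the periodic translates of $g^2$
sum to one. This costs at most $C/L_0$ per particle. Place non-interacting
copies in the large torus, and add the missing fraction $C/L_0$ of the
particles in the constant orbital, at a cost of at most $\mu$ each. The
resulting error in the energy density is at most $C\kappa/\lambda$.

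{\it Lower bound.} For $t\in[h,h^2]$ put $\tilde\eta=\chi_t(\eta)$ and
$\eta^\sharp=\eta-\tilde\eta$, and split $\xi=\tilde\xi+\xi^\sharp$
accordingly. With a small constant $\epsilon$, we use (\ref{square}) with
\[
W=\W[\tilde\eta]+\epsilon\B\psi,\qquad
\psi=\frac{\chi_{h^2}(\eta)\,\eta^{2m}}{h^{2m}+\eta^{2m}},\qquad
\B=\nabla(\omega+\kappa\hat v)^{-1}(1-\Delta)^{-3}.
\]
The operator $\B$ is uniformly bounded on $L^2$. Its kernel, and the
derivatives of the kernel up to order six, have $L^1$ norm $\prec1$. We
compare $\cH(W)$ with $\cH(\W)$ evaluated at $\tilde\eta$. The difference
consists of four kinds of terms.

(a) The terms $\frac12\langle\xi^\sharp,v\xi^\sharp\rangle+
\langle\xi^\sharp,(v+\Delta u)\tilde\xi\rangle$. The second is at most
$Ct\|\eta^\sharp\|_1$ in modulus.

(b) The terms $-\epsilon\int\xi\,\dv\B\psi
-2\epsilon\int\W_0[\tilde\eta]\cdot\B\psi-\epsilon^2\|\B\psi\|_2^2$. They
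equal
\[
\epsilon\int\eta\psi-\epsilon\Big\langle
\frac{\kappa\hat v}{\omega+\kappa\hat v}\,\tilde\eta
+\frac{\kappa\hat v+2k^2\hat u}{\omega+\kappa\hat v}\,\eta^\sharp,\ \psi
\Big\rangle-\epsilon^2\|\B\psi\|_2^2 .
\]
The squares of the two multipliers are at most $C\kappa\hat u$ and $C\hat v$,
and $\psi^2\leq\eta\psi$. For small $\epsilon$ these terms are thus at least
$\frac\epsilon2\int\eta\psi-\frac14\kappa\langle\tilde\xi,u\tilde\xi\rangle
-\frac12\langle\xi^\sharp,v\xi^\sharp\rangle$.

(c) The terms of $\tr W$ that contain $1-\chi_t'(\eta)$ or $d\psi/d\eta$. They
are $\prec\int\varrho\,(1_{|\eta|>t}+|d\psi/d\eta|)$.

(d) The rest. Each contains $\xi^\sharp$ or $\B\psi$, together with $\rl$ or
$\W-\W_0$. They are $\prec\rl h^4(\|\eta^\sharp\|_1+\|\psi\|_1)$.

We have $|d\psi/d\eta|\leq C|\psi/\eta|$. Where $|\eta|\geq\sqrt h$, the terms
with $\psi$ in (c) and (d) are absorbed by $\frac\epsilon4\eta\psi$. Elsewhere
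they are less than $\kappa$. Using (\ref{H1}) and
$\int\tilde\eta=-\int\eta^\sharp$, we obtain
\[
\cH(W)\geq(e_*-C\kappa h^5)L^3+\tfrac12\kappa\langle\tilde\xi,u\tilde\xi\rangle
+\tfrac\epsilon4\int\eta\psi-Ct\int|\eta|1_{|\eta|>t}.
\]
The average of $t|\eta|1_{|\eta|>t}$ over $t\in[h,h^2]$, with weight $dt/t$,
is at most $C\eta\psi/\log h$. We can therefore choose $t$ so that the last
term is absorbed in expectation. With the upper bound, this gives the energy
estimate and
\[
\E|b_1-W(x_1)|^2+\kappa L^{-3}\E\langle\tilde\xi,u\tilde\xi\rangle
+\E[\eta\psi](0)\leq C(\kappa/\lambda+\mathsf e).
\]
By (\ref{palm}), dropping $\B\psi$ and replacing $\tilde\eta$ by $\bar\eta$
costs a factor $\prec h^4$. Eq.~(\ref{ir}) then gives (\ref{struct}).
\end{proof}

We now turn to the state $\Phi$ of Theorem~\ref{T2}, with $D>0$. For each
$\lambda$ we consider an arbitrary sequence with $N\to\infty$ and $D/L\to0$.
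All inequalities are meant for large $N$, and $o_N(1)$ tends to zero at fixed
$\lambda$. A quantity is {\it negligible} if its upper limit in $N$ is
$O(\lambda^M)$ for every $M$. From now on $A=|\Phi|$, whose energy is at most
$E_0+D$. Since $K$ is arbitrary, the last term on the left of (\ref{struct})
is negligible. Choose $\ell\simeq\lambda^{1/100}$ with $\bar L=L/\ell$ an
integer.

Let $\Psi_t=e^{-t(H-E_0)}A$ and $D_t=\int\Psi_t^2|\nabla(\Phi/\Psi_t)|^2$. The
Feynman-Kac formula gives $\Psi_t\geq e^{-tD}A$, and the ground state
representation gives $D_t=D+\partial_t\int A^2\log\Psi_t$. By Jensen's
inequality $\int A^2\log(\Psi_t/A)\leq0$. Hence
$\int_{\ell^2/2}^{\ell^2}D_t\,dt\leq\ell^2D$, and there is
$\tau\in[\ell^2/2,\ell^2]$ such that
\begin{equation}\label{F}
\Psi=\Psi_\tau,\quad F=\Phi/\Psi\qquad\text{satisfy}\qquad
|F|\leq e^{\tau D},\quad\int\Psi^2|\nabla F|^2\leq2D .
\end{equation}
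In particular, $b_1$ differs from $\lambda^{-1/2}\nabla_1\log\Psi$ by $o_N(1)$
in $L^2(A^2)$.

On paths $X_t=(x_j(t))$, $|t|\leq\tau$, with $x_j=x_j(0)$, define
\[
d\PP=A(X_{-\tau})A(X_\tau)\,e^{-\int(V-E_0)dt}\,d({\rm Wiener}),\qquad
d\Q=|F(X_0)|^2d\PP .
\]
The marginals at time zero are $\Psi^2$ and $A^2$. We extend $\E$ to mean
expectation in the probability measure $\Q$. Jensen's inequality and the
Feynman-Kac formula give
\begin{equation}\label{DV}
\E g\leq2\tau D+\log\int e^g\,d\PP,\qquad
\int e^{\int U_t(X_t)dt}d\PP\leq e^{\int\sup{\rm spec}(U_t-H+E_0)\,dt}.
\end{equation}

\begin{lem}[World lines]\label{L3}
Under $\Q$ we have $x_j(t)=x_j+\sqrt2B_j(t)+d_j(t)$, where the $B_j$ are
two-sided Brownian motions, independent of each other and of $X_0$, and
\begin{equation}\label{drift}
d_j(\pm t)=2\rl\int_0^t\W[\bar\eta(X_{\pm s})](x_j(\pm s))\,ds+r_j(\pm t),
\qquad\E\sup|r_j|^2\leq\lambda^{-2}\kappa .
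\end{equation}
The time integral of $\E[|\eta|1_{|\eta|>h}](0)$ is negligible.
\end{lem}

\begin{proof}
For $t>0$ the process has drift $2\nabla\log\Psi_{\tau-t}$ and density
$A_t^2=\alpha_t\Psi_{\tau-t}$, where $\alpha_t=e^{-t(H-E_0)}(A^2/\Psi)$. Let
$\mathcal E_t=\langle A_t,(H-E_0)A_t\rangle$. Taking $U_t=(H-E_0)A_t/A_t$ in
(\ref{DV}) gives $\int_0^\tau\mathcal E_t\,dt\leq2\tau D$. Moreover
\[
\int A_t^2\big|\nabla\log(A_t/\Psi_{\tau-t})\big|^2
=\mathcal E_t-\langle\alpha_t,(H-E_0)\Psi_{\tau-t}\rangle
=\mathcal E_t-D+D_\tau\leq\mathcal E_t+D .
\]
Apply Lemma~\ref{L2} to $A_t$ and integrate over $t$.
\end{proof}

The current of $\Phi$ is
$\mathfrak j_j={\rm Im}\,\bar\Phi\nabla_j\Phi=\Psi^2\,{\rm Im}\,\bar F\nabla_jF$.
It is translation invariant and divergence free, and
$\sum_j\int\mathfrak j_j=\mathbf p$. By (\ref{F}), any flow $(Y_j)$ satisfies
\begin{equation}\label{CS}
\Big|\sum_j\int\mathfrak j_j\cdot Y_j\Big|\leq
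\Big(2D\sum_j\E|Y_j|^2\Big)^{1/2}.
\end{equation}

\begin{lem}[The current sees only the mean flow]\label{L4}
Let $Y$ be a finite sum of vector fields $\prec_\ell\lambda^{-C}$ of bounded
degree, with kernels supported within distance $\lambda^{-C}$. Put
$\Lambda(Y)=\sum_j\int\mathfrak j_j\cdot Y[\bar\eta](x_j)$. Then
$\big(\Lambda(Y)-\mathbf p\cdot\E\,Y[\bar\eta](x_1)\big)/\sqrt{ND}$ is
negligible.
\end{lem}

\begin{proof}
Take $K$ large. We use two identities. First, $\mathfrak j$ is orthogonal to
gradients. Second, for an antisymmetric matrix $\sigma_{ab}(X)$ indexed by the
$3N$ coordinates,
\begin{equation}\label{curl}
\Big|\sum_{a,b}\int\mathfrak j_b\,\Psi^{-2}\partial_a(\Psi^2\sigma_{ab})\Big|
=\Big|\sum_{a,b}\int\Psi^2\sigma_{ab}\,{\rm Im}\,\partial_a\bar F\,\partial_bF\Big|
\leq2D\sup\|\sigma\|.
\end{equation}

For a field $Y$, let $\sigma$ be the exterior derivative of the flow
$Y[\bar\eta](x_j)$. Multiply its $(i,j)$ block by smooth cutoffs, which are
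one if $|\eta|\leq2h$ at $x_i$ and $x_j$, and zero if one of these values
exceeds $3h$. Schur's test gives $\|\sigma\|\leq\lambda^{-C}$, so (\ref{curl})
is $o_N(1)\sqrt{ND}$. We replace $\nabla_i\log\Psi$ by $\rl\W[\bar\eta](x_i)$,
and estimate the error by (\ref{struct}) and (\ref{CS}).

The remaining flows are bounded by $\lambda^{-C}$. They agree with the
polynomial expressions below, evaluated at $\bar\eta$, up to
$\lambda^{-C}k*(|\eta|1_{|\eta|>h})$ with $\|k^*\|_1\leq1$, and up to periodic
images. By (\ref{palm}) these differences are negligible. The same applies to
gradients, so $\Lambda(\nabla G')/\sqrt{ND}$ is negligible for polynomial $G$.

Write $Y_y=\delta Y/\delta\xi(y)$. Modulo a gradient, the flow in
(\ref{curl}) is the field
\begin{align*}
&\Delta Y+\int\xi\,\Delta_yY_y\,dy+2\rl\nabla_x\!\cdot\!\nabla_yY_y\big|_{y=x}
+\int(1+\rl\xi)\,\nabla_y\!\cdot\!\nabla_{y'}Y_{yy'}\big|_{y'=y}\,dy\\
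&+2\rl\big(\W\!\cdot\!\nabla Y-\nabla Y\!\cdot\!\W\big)
+2\int(1+\rl\xi(y))\big[\W(y)\!\cdot\!\nabla_yY_y(x)
-\nabla_xY_x(y)\!\cdot\!\W(y)\big]dy .
\end{align*}
Add the gradient $2\nabla(\int Y\cdot\W_0)'$. The result is
$-\mathbf AY+\mathbf RY$, where
\[
e^{-t\mathbf A}Y=e^{-t\Omega}\,Y[e^{-t\omega}\theta],\qquad
\Omega=k^2+2\hat u\,k\otimes k .
\]
The remainder $\mathbf R$ has one term that lowers the degree by two. Each of
its other terms gains $\lambda^{j/2}$ for some $j\geq1$ and raises the degree
by at most $j$. Every term of $\mathbf R$, and $\sigma$ as well,
differentiates the kernel of $Y$ at least once. At most two derivatives and
one restriction of a variable occur in a term, which costs $\ell^{-5}$.

Let $Y\prec_\ell B$ have degree $n\geq1$, and call $B(h\ell^{-6})^n$ its
weight. Apply the above to $Y^*=\int_0^{1/\kappa}e^{-t\mathbf A}Y\,dt$. We have
$e^{-t\Omega}=e^{-tk^2}+(e^{-t\omega}-e^{-tk^2})\,k\otimes k/k^2$, and its
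kernel is $\prec1$ for $t\leq1/\kappa$, as in (\ref{ker}). So the first
derivatives of the kernel of $Y^*$ are $\prec_\ell B/\ell$. Now
$\mathbf AY^*=Y-e^{-\mathbf A/\kappa}Y$, and the last field is controlled by
the second term in (\ref{struct}). We conclude that
\[
|\Lambda(Y)-\Lambda(\mathbf RY^*)|\leq
\lambda^{-C}\sqrt\kappa\;B(h\ell^{-6})^n\sqrt{ND},
\]
where the exponent $C$ does not depend on $K$. Each term of $\mathbf RY^*$ has
a weight smaller than that of $Y$ by at least $\lambda^{1/5}$. After finitely
many iterations only constant fields and tiny weights remain. For any $M$, a
large $K$ thus gives a vector $\mathbf c$, computed from $Y$ alone, with
$|\Lambda(Y)-\mathbf c\cdot\mathbf p|\leq\lambda^M\sqrt{ND}$.

Finally, the argument applies equally to the current $\mathfrak j_j=A^2e$ for
a unit vector $e$, with $N$ in place of $\sqrt{ND}$. This current is
divergence free, and (\ref{curl}) is $o_N(1)N$ for it by (\ref{F}). Hence
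$\mathbf c=\E\,Y[\bar\eta](x_1)+O(\lambda^M)$.
\end{proof}

We come to the global part. It needs estimates with no error proportional to
the volume, and these rest on the next lemma.

\begin{lem}[Density in a weak external field]\label{L5}
There is a constant $s>0$ such that, for $|f|\leq s$, the one-particle density
$\rho_f$ of the ground state of $H+\sum_jf(x_j)$ satisfies
$c\leq\lambda\rho_f(x)\leq C$ for all $x$.
\end{lem}

\begin{proof}
Let $H_n$ and $E_n$ be the Hamiltonian and ground state energy for $n$
particles in the same box. Recall that Bose symmetry does not raise $E_n$. Let
$\psi$ be the ground state of $H_N$, and $H'=H_{N-1}-E_{N-1}\geq0$, acting on
$x_2,\dots,x_N$. Inserting a constant orbital gives $E_N-E_{N-1}\leq\mu+s$.
For a smooth cutoff $g$, the eigenvalue equation then gives
\begin{equation}\label{ims}
\Big\langle g(x_1)\psi,\Big(-\Delta_1+H'+\lambda\sum_{j\geq2}v(x_1-x_j)\Big)
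g(x_1)\psi\Big\rangle\leq\frac CN\int_{{\rm supp}\,g}\rho_f .
\end{equation}
Since $v(0)>0$, the number $n_Q$ of particles in a small fixed cube obeys
$\lambda\langle n_Q(n_Q-1)\rangle\leq C\sup_{Q'}\langle n_{Q'}\rangle$. Hence
$\langle n_Q^2\rangle\leq C\lambda^{-2}$. The Feynman-Kac formula gives
$\sqrt{\rho_f}\leq Ce^{\Delta}\sqrt{\rho_f}$, and the upper bound follows.

Averaging over the omitted particle gives $E_{N+1}\geq(1+1/N)E_N$, and
$\hat v\geq0$ gives $E_N/N\geq\mu/2-\lambda v(0)/2-s$. Insert a particle in an
orbital of large fixed radius, and take $s=\mu/10$. This shows that every ball
of some fixed radius $R_1$ contains on average at least $c/\lambda$ particles.

Let $g=1$ on the ball $B(x,R_1)$, with support in $B(x,R_1+1)$, and put
$\bar\psi=\int g(y)\psi(y,\cdot)dy$. By (\ref{ims}) and Nash's inequality,
$\|\bar\psi\|^2\geq cL^{-3}$. Let $U$ be $\lambda\|v\|_\infty$ times the number
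of particles in $B(x,3R_1)$. Then
$\langle\bar\psi,(H'+U)\bar\psi\rangle\leq CL^{-3}$. Confining the first
particle to $B(x,2R_1)$ in the Feynman-Kac formula gives
$\psi(x,\cdot)\geq c\,e^{-H'-U}\bar\psi$. By Jensen's inequality,
$\|\psi(x,\cdot)\|^2\geq cL^{-3}$, which is the lower bound.
\end{proof}

Apply the Hellmann-Feynman theorem to $f=\pm s1_S$, and use the second bound
in (\ref{DV}). For every set $S$ and time interval $I$, the number $n_S$ of
particles in $S$ satisfies
\begin{equation}\label{occ}
\PP\Big(\frac\lambda{|I||S|}\int_In_S\,dt\notin[c,C]\Big)
\leq2e^{-c|I||S|/\lambda}.
\end{equation}

Next we select particles whose positions are conditionally independent.
Consider the lattice of spacing $\ell$. For a site $y$, let $\phi_y$ be a
smooth probability density supported in $B(y,\ell)$. For an edge $e$ with
midpoint $c_e$, let $\phi_e$ be a smooth log-concave probability density,
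positive exactly in $B(c_e,2\ell)$. These are rescaled translates of two fixed
radial functions.

Given the path of particle $j$ and a nearby edge $e$, put
\[
\beta_j(t)=x_j(t)-(1-|t|/\tau)(x_j-c_e),\qquad
a_j=\beta_j(\tau)+\beta_j(-\tau)-2c_e .
\]
In the variables $(\beta_j,x_j)$, Wiener measure has the density
$g_j=\exp\{[(x_j-c_e)\cdot a_j-|x_j-c_e|^2]/2\tau\}$. Independently for each
$j$, make the particle a {\it candidate} for at most one edge, choosing $e$
with probability
\[
\alpha_{je}=c\,\ell^3\phi_e(x_j)\,e^{-|a_j|^2/\tau}/g_j .
\]
For other particles let $\beta_j$ be the path itself. Fix a smooth even
$\bar v\geq0$, supported in $B(0,3)$, with $\bar v\geq\|v\|_\infty$ on
$B(0,2)$. As in \cite{ES}, join each pair by a bond, independently, with
probability $1-e^{-\theta_{ij}}$, where
\[
\theta_{ij}=\lambda\int\big[\bar v(\beta_i-\beta_j)-v(x_i(t)-x_j(t))\big]dt\geq0 .
\]
A candidate with no bond is {\it active}. Let $n_e$ be the number of active
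particles on $e$.

Let $\mathcal F$ record all these choices, all the $\beta_j$, and the
positions of the particles that are not active. The weight of an unbonded pair
depends only on the $\beta$'s, and $\alpha_{je}$ cancels $g_j$. Therefore,
{\it under $\PP$ and given $\mathcal F$, the active positions are independent,
with densities $\phi_e$.} A site is {\it good} if $n_e\geq n_0=c_0\ell^3/\lambda$
on its six edges, with $c_0$ a small constant. Otherwise it is {\it bad}.

\begin{lem}[Supply of active particles]\label{L6}
For every set $\mathcal S$ of sites,
$\PP(\text{all sites of }\mathcal S\text{ are bad})\leq q^{|\mathcal S|}$,
where $q=\exp(-\lambda^{-1/2})$.
\end{lem}

\begin{proof}
We first bound the number of particles that visit a set $S$ during an interval
of length $2t_0$, and whose paths have diameter more than $2r$ in that
interval. Let $S^r$ be the $r$-neighborhood of $S$.

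The measure $\PP$ is the stationary ground state diffusion, multiplied by
normalized functions of $X_{-\tau}$ and of $X_\tau$. By the Schwarz
inequality, an event has $\PP$-measure at most $\sqrt p$ if, for the
diffusion, it has probability at most $p$ given one of these endpoints. The
increments of the diffusion are $1/\sqrt2$ times the difference of the
increments of its forward and backward Brownian motions \cite{LZ}. For a
particle to be counted, one of the six martingales
$m_j=\int1_{S^r}(x_j(t))\,dB_j^{\rm f,b}$ must therefore reach $r/5$ in
modulus.

Stop $m_j$ there, and let $t_j\leq2t_0$ be its quadratic variation. The
martingale $Z_j=\cosh(m_j/\sqrt{t_0})\,e^{-t_j/2t_0}$ satisfies
\[
e^{-1}\big(\cosh(m_j/\sqrt{t_0})-1\big)\leq Z_j-1+t_j/2t_0 .
\]
By (\ref{occ}) we may assume $\sum_jt_j\leq Ct_0|S^r|/\lambda$. Apply the
exponential martingale inequality to $\sum_j(Z_j-1)$. For $r/\sqrt{t_0}$ a
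large constant, the number in question is then at most
$Ce^{-cr/\sqrt{t_0}}|S^r|/\lambda$, outside an event of measure
$Ce^{-ct_0|S|/\lambda}$.

Fix a small $\epsilon$ and let $I=[-\epsilon\tau,\epsilon\tau]$. Call a
particle fast if its path has diameter more than $\ell/2$ on $I$, or more than
$\ell/\epsilon$ on $[-\tau,\tau]$. For a site $y$ consider three conditions:
\begin{itemize}
\item[(i)] the average over $I$ of $n_{B(y,\ell/2)}$ is at least
$c_1\ell^3/\lambda$;
\item[(ii)] fast particles contribute at most $c_1\ell^3/2\lambda$ to this
average;
\item[(iii)] the average over $[-\tau,\tau]$ of $n_{B(y,10)}$ is at most
$C/\lambda$.
\end{itemize}
If all three hold, at least $c_1\ell^3/2\lambda$ particles have
$\alpha_{je}\geq c$ for all six edges at $y$, and
$\sum_i\theta_{ij}\leq C\tau$. A bond spoils at most two of them. By
Chernoff's bound, $y$ is then good except with probability
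$Ce^{-c\ell^3/\lambda}$, independently for distant sites.

Choose $\mathcal S'\subset\mathcal S$ with mutual distances at least $30$ and
$|\mathcal S'|\geq c\ell^3|\mathcal S|$. If all its sites are bad, a quarter of
them fail for the same one of these four reasons. Apply the preceding bounds
to the union of the corresponding balls, and sum over subsets of
$\mathcal S'$. The result is at most $\exp(-c\ell^8|\mathcal S|/\lambda)$.
\end{proof}

Give each edge $e=(y^-,y^+)$ its positive direction $\hat e$, and define
\[
\zeta_e^\pm=\frac1{n_e}\sum_{j\text{ active on }e}
\frac{\phi_{y^\pm}(x_j)}{\phi_e(x_j)}-1,\qquad
\mathbf t_e(x)=\hat e\int_0^1\phi_{y^-}(x-s\ell\hat e)\,ds .
\]
We set $\zeta_e^\pm=0$ unless both endpoints are good. Given $\mathcal F$, the
variables of different edges are independent, with mean zero and variance at
most $C/n_0$.

\begin{lem}[Ring exchange]\label{L7}
For every $M$ there are polynomials $Z_e$ of bounded degree in the
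$\zeta_g^\pm$, with nonrandom coefficients at most $\lambda^{-C}$ and with $g$
within distance $\lambda^{-C}$ of $e$, for which the following holds. Put
\[
J_j=\frac{\ell^3}{\lambda n_e}\,\frac{\mathbf t_e(x_j)}{\phi_e(x_j)}\,Z_e
\]
if $j$ is active on an admitted edge $e$, and $J_j=0$ otherwise. Here admitted
edges have good endpoints, and the expected fraction of edges not admitted is
negligible. Then
\[
\Big|\sum_j\int\mathfrak j_j\cdot\E[J_j|X_0]\Big|\leq\lambda^M\sqrt{ND},
\qquad\Big|\frac1N\sum_j\E J_j-\hat z\Big|\leq\lambda^M .
\]
\end{lem}

\begin{proof}
{\it Tubes and routes.} We measure lattice distances in units of $\ell$.
Choose $w\leq\bar L^{2/3}$ and $w'$ with
\[
w'^2/\bar L\to\infty,\qquad w'/w\to0,\qquad Dw^2/\bar L^2\to0 .
\]
Cover all but a fraction $o_N(1)$ of the lattice by $n_T$ disjoint tubes $T$
of cross section $w\times w$, parallel to the $z$ axis. Then $D/n_T\to0$. In a
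tube, define a random transverse position at height $t$ by
\[
\Gamma(t)=U+\sum_{k,i}2^{3k/4}\,U_{ki}\,\big(1-2^{-k-1}|t-2^ki|\big)_+ .
\]
The sum runs over $1\leq2^{3k/4}\leq w'$ and $0\leq2^ki<\bar L$, and distances
are periodic. The $U_{ki}$ are independent and uniform on $[-1,1]^2$. The
point $U$ is uniform on the cross section minus a boundary layer of width
$Cw'$, a set of area $\mathsf a\simeq w^2$. The curve $\Gamma$ is Lipschitz.
Rounding it, and joining successive heights by a fixed rule, gives a simple
closed lattice path $\pi$, which we call the route. We write $\mathsf E$ for
the average over routes.

For two independent routes put $o_t=e^{-|\Gamma(t)-\Gamma'(t)|}$ and
$\cO=\sum_to_t$. They share at most $C\cO$ edges. If $t$ is at distance $d$
from a set of heights, some tent in the sum vanishes on that set and is at
least $c\min(d^{3/4},w')$ at $t$. Integrating $o_t$ over its coefficient gives
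at most $C((1+d)^{-3/2}+w'^{-2})$, which has a bounded sum over
$d\leq\bar L$. In a product of $o_t$'s, order the heights by their distance
from the first, integrate them one at a time, and finish with $U$. This gives
\begin{equation}\label{over}
\mathsf E\,\cO e^{c\cO}\leq C\frac{\bar L}{w^2},\qquad
\mathsf E\sum_{|t-t'|\geq R}o_to_{t'}\leq
C\frac{\bar L}{w^2}\big(R^{-1/2}+o_N(1)\big).
\end{equation}

{\it Detours.} Group the bad sites of $T$ into clusters $\cC$, connected by
steps of $\ell^\infty$-length at most three. Their unit neighborhoods $\cC^+$
are disjoint. Suppose that all clusters have fewer than $\bar L^{1/4}$ sites.

We use Kesten's theorem \cite{Tim}: if a finite subset of $\mathbb Z^3$ is
connected by steps of $\ell^\infty$-length one, then its
$\ell^\infty$-neighbors in the unbounded component of the complement form a
nearest-neighbor connected set. Suppose some height is not reached by any
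$\cC^+$ with $\cC$ meeting $\pi$. Start at that height, follow $\pi$, pass
around each bad component along this boundary, and erase loops. The result is
a simple cycle $\pi^*$ of good sites, contained in $\pi$ and these $\cC^+$. It
agrees with $\pi$ at all heights that they do not reach. If there is no free
height, set $\pi^*=\emptyset$.

{\it The exchange identity.} Let $\E_T$ integrate the active positions on the
edges of $T$, given $\mathcal F$ and all other positions. Multiplying by
$1+\zeta_e^\pm$ changes the density of one particle of $e$ to $\phi_{y^\pm}$.
Do this for every edge of $\pi^*$, either always at its head or always at its
tail. The heads and the tails of a cycle are the same set and $F$ is
symmetric, so the two integrals of $F$ agree. Starting at height zero, change
the edges from tail to head one at a time. Since
$\phi_{y^+}-\phi_{y^-}=-\ell\dv\mathbf t_e$, we obtain
\begin{equation}\label{ring}
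\sum_e\E_T\big[f_e\,z_e(\pi^*)\big]=0,\qquad
f_e=\frac1{n_e}\sum_{j\text{ active on }e}
\frac{\mathbf t_e(x_j)}{\phi_e(x_j)}\cdot\nabla_jF .
\end{equation}
Here $z_e(\pi^*)=0$ if $e\notin\pi^*$. Otherwise
$z_e(\pi^*)=\pm\prod_{g\in\pi^*\setminus e}(1+\zeta_g^\pm)$, with heads before
$e$ and tails after $e$. The overall sign is the direction in which $e$ is
traversed.

Let $z_e^{\rm loc}(\pi)$ be the same expression for $\pi$ itself, keeping only
the monomials of degree at most $m$ in the edges within $R$ heights of $e$.
Define $Z_e=\mathsf a\,\mathsf E\,z_e^{\rm loc}(\pi)$, and
$Z_e^*=\mathsf a\,\mathsf E\,z_e(\pi^*)$. Away from the boundary layer, the
constant term of $Z_e$ is $1$ for vertical edges and $0$ for horizontal ones.
Outside the tubes we set $Z_e=0$.

{\it The second moment.} Write $\sum_e\E_T|Z_e-Z_e^*|^2$ as $\mathsf a^2$
times an average over two routes. By orthogonality, only sets of edges common
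to $\pi\cup\pi^*$ and $\pi'\cup\pi'^*$ contribute, each edge with a factor at
most $C/n_0$. Call a cluster shared if $\cC^+$ meets both routes. A common
edge lies in $\pi\cap\pi'$ or in the neighborhood of a shared cluster. There
are three cases.

(a) Shared clusters exist, of total size $s$. The contribution of all $e$
together is at most $Ce^{c\cO/2}e^s$.

(b) None exists, but a cluster $\cC$ lies within $C(R+|\cC|)$ of
$e\in\pi\cap\pi'$. This $e$ contributes at most $Ce^{c\cO/2}$.

(c) Otherwise neither route is altered within $R$ heights of $e$, and the
local monomials cancel. This $e$ contributes at most
$Ce^{c\cO/2}(n_0^{-m}+1_e)$, where $1_e$ indicates that the routes share an
edge more than $R$ heights from $e$.

We bound the events in (a) and (b) by sums over connected sets, or families of
disjoint connected sets, of the indicators that these sets are bad. This gives
\[
\sum_{e\subset T}\E_T|Z_e-Z_e^*|^2\leq C\bar Lw^2\,\Xi_T,
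\]
where $\Xi_T$ is a nonnegative combination of indicators
$1[\mathcal S\text{ is bad}]$ with $\mathcal S\subset T$. We add to $\Xi_T$ the
fraction of bad sites in $T$, and $q^{-1}$ times the number of bad connected
sets with at least $\bar L^{1/4}$ sites.

Let $\bar\Xi$ be the result of replacing each indicator by $q^{|\mathcal S|}$.
There are at most $C^k\cO$ shared connected sets of size $k$, so the sum in
(a) becomes at most $Ce^{c\cO/2}(e^{Cq\cO}-1)$. Using (\ref{over}), and the
Schwarz inequality for the term $1_e$, we find
\[
\bar\Xi\leq C\big(qR^3+n_0^{-m}+R^{-1/4}\big)+o_N(1).
\]
With $R=\lambda^{-12M}$ and $m$ large, this is at most $C\lambda^{3M}$.

The tubes are disjoint, so Lemma~\ref{L6} gives
$\int\prod_T(1+q\,\Xi_T)\,d\PP\leq(1+q\bar\Xi)^{n_T}$. By (\ref{DV}) and
$D/n_T\to0$,
\begin{equation}\label{tilt}
\frac1{n_T}\sum_T\E\min(\Xi_T,1/q)\leq2\bar\Xi+o_N(1).
\end{equation}
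The same argument shows that the expected fraction of bad sites is negligible.
We admit the edges with good endpoints in tubes with $\Xi_T<1/q$. Such tubes
have no large cluster, and the expected fraction of other tubes is negligible
by (\ref{tilt}).

{\it Conclusion.} Let $F_T=\E_TF$, and let $D_T$ be the part of
$\int\Psi^2|\nabla F|^2$ due to the active particles of $T$, so that
$\sum_TD_T\leq2D$. The densities $\phi_e$ satisfy a Poincar\'e inequality, and
so does their product. Hence $\int|F-F_T|^2d\PP\leq CD_T$.

Multiply (\ref{ring}) by $\mathsf a\ell^3\bar F_T/\lambda$, average over routes,
integrate, and sum over the admitted tubes. We have
$\sum_e\int|f_e|^2d\PP\leq CD/n_0$ and $|F_T|^2\leq\E_T|F|^2$. By the Schwarz
inequality and (\ref{tilt}), replacing $Z_e^*$ by $Z_e$ costs
$C(ND\bar\Xi)^{1/2}$. Since $|J_j|\leq\lambda^{-C}$, replacing $\bar F_T$ by
$\bar F$ then costs $\lambda^{-C}(\bar Lw^2)^{1/2}D=o_N(1)\sqrt{ND}$. The
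imaginary part is the first claim.

For the second claim, replace $|F|^2$ by $|F_T|^2$ in each tube, at a cost
$o_N(1)$. Then $\E_T$ leaves only the constant terms of the $Z_e$.
\end{proof}

\begin{lem}[Polynomial approximation]\label{L8}
For every $M'$ there is a field $Y$ as in Lemma~\ref{L4} such that replacing
$\E[J_j|X_0]$ by $Y[\bar\eta](x_j)$ changes the two quantities in
Lemma~\ref{L7} by at most $\lambda^{M'}\sqrt{ND}$ and $\lambda^{M'}$,
respectively.
\end{lem}

\begin{proof}
We approximate $\E[J_1|X_0]$ in $L^2(A^2)$. All the quantities that occur are
bounded by a power of $1/\lambda$, so events of negligible probability can be
discarded.

By Lemma~\ref{L3}, which holds for every $K$, the probability that
$\sup|B_j|>\frac14$ or $\sup|d_j|>\tau\lambda^{1/4}$ is negligible. Call such a
particle exceptional, and replace the offending function by zero. By
(\ref{palm}) we may assume that $|\eta|\leq2h$ at time zero within distance
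$\lambda^{-C}$ of $x_1$, and that the edges of tubes in this region are
admitted. The expected time spent in the region by exceptional particles, or
by points with $|\eta|>h$, is negligible too. So the replacement causes
negligible errors, and we may drop the truncation in (\ref{drift}). We may
also cut off the kernels of $\W$ at distance $\kappa^{-2}$. The density in the
region is now at most $C/\lambda$ at all times, and
$\Theta_j=\sum_i\theta_{ij}\leq C\tau$.

{\it Step 1.} For a Brownian path started at $x$, the mean of $\alpha_{je}$ is
a constant multiple of $\ell^3\phi_e(x)$. The drift changes $\alpha_{je}$ by at
most $C\ell\lambda^{1/4}$, and bonds remove a fraction $O(\tau)$ of the
candidates. By Hoeffding's and Chernoff's inequalities and $|\eta|\leq2h$, we
have $n_e=\bar n(1+O(\tau))$ outside a negligible event. Here
$\bar n\simeq\ell^3/\lambda$ is not random.

Expand each $1/n_e$ about $1/\bar n$ to high order. Then $J_1$ becomes a
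polynomial in sums of smooth functions over active particles. The probability
that a given finite set $I$ of candidates has no bond is
$\exp(-\sum_{j\in I}\Theta_j+\sum_{i<j\in I}\theta_{ij})$. The exponent is
$O(\tau)$, and we expand it to high order. Then we average over the choice of
candidates. Coinciding indices are removed by inclusion and exclusion.

{\it Step 2.} We are left with finitely many terms of the form
\begin{equation}\label{expr}
\lambda^n\sum_{j_1,\dots,j_n}k(z_1,z_{j_1},\dots,z_{j_n})\,
d_{i_1}(t_1)\cdots d_{i_r}(t_r),\qquad i_a\in\{1,j_1,\dots,j_n\},
\end{equation}
possibly integrated over times. At first $r=0$ and the $z_j$ are the true
paths. The kernel $k$ depends smoothly on the paths at finitely many times.
Its derivatives of order $p$ are at most $B\ell^{-p}$ times a function of the
$x_{j_a}-x_1$ whose suprema over unit cubes have sum $\prec1$. Initially
$B\leq\lambda^{-C}$, with $C$ independent of $K$. Such a term is
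$\prec B\tau^r$, and we call $B\tau^r$ its weight.

Taylor expand in the $d_j$, so that the $z_j$ become the free paths
$x_j+\sqrt2B_j$. Each new factor $d_j$ reduces the weight by
$\tau/\ell\leq\ell$. Then substitute (\ref{drift}) for one factor $d_j$. The
field $\rl\W$ is a polynomial in $\lambda\sum_i\delta_{x_i(t)}$ with kernels
$\prec1$. So the substitution keeps the weight and lowers $r$ by one, and we
can Taylor expand again. After finitely many steps, every term has either
$r=0$ or an arbitrarily small weight. The remainders $r_j$ contribute
$\prec\lambda^{-C}\sqrt\kappa$ in $L^1$, which is as small as we wish for
large $K$.

{\it Step 3.} In the terms with $r=0$, average over the independent $B_j$. The
result is a polynomial in $\sum_j\delta_{x_j}$, hence in $\xi$, with compactly
supported kernels $\prec_\ell\lambda^{-C}$. Evaluating it at $\bar\eta$ changes
it only on a negligible event. It still depends on the position of the
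lattice. Since $\mathfrak j$ and $A$ are translation invariant, we may average
it over all translations, which gives $Y$. Eq.~(\ref{CS}) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Lemmas~\ref{L7} and~\ref{L8} give a field $Y$ with
$|\Lambda(Y)|\leq2\lambda^M\sqrt{ND}$ and
$|\E\,Y[\bar\eta](x_1)-\hat z|\leq2\lambda^M$. By (\ref{CS}),
$|\mathbf p|\leq\sqrt{2ND}$. Lemma~\ref{L4} therefore gives
$|p_z|\leq C\lambda^M\sqrt{ND}$ for small $\lambda$. This holds along every
sequence with $N\to\infty$ and $D/L\to0$, and $M$ is arbitrary. If the theorem
failed, its counterexamples would form a sequence violating this bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
The ground state $\Psi^0$ of $H$, used as a trial function, gives the upper
bound. Choose a ground state $\Phi$ of (\ref{twist}) with definite momentum.
It is an eigenfunction of $H$, and $D+2\varphi p_z/L\leq0$. With
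$p_z^2\leq ND$ this gives $D\leq4\varphi^2L/\lambda$. For
$\varphi^2\leq\lambda\varepsilon_0/4$, Theorem~\ref{T2} applies, and
\[
E(\varphi)-E_0-N\frac{\varphi^2}{L^2}\geq D-\frac{2|\varphi|}L\sqrt{\lambda^MND}
\geq-\lambda^MN\frac{\varphi^2}{L^2}.
\]

It remains to bound $f_0$. Let $f_k$ be the momentum distribution of
$\Psi^0$, and $\mathcal T=N\sum k^2f_k$ its kinetic energy. By
Lemma~\ref{L2}, applied to $v$ and to $v/2$, doubling the kinetic term in $H$
raises the ground state energy by
\[
L^3\int\Big[\frac{k^2\hat v}{\sqrt{k^4+k^2\hat v}+k^2}
-\frac{k^2\hat v}{\sqrt{k^4+2k^2\hat v}+k^2}\Big]\frac{dk}{(2\pi)^3}+o(L^3),
\]
where $o$ refers to $\lambda\to0$. Hence $\mathcal T\geq cL^3$. Also
$\mathcal T\leq v(0)L^3/2$, because $E_0\leq\mu L^3/2\lambda$.

Next, $H-E_0\geq-\Delta_1-\mu$, and $-\Delta v$ is of positive type. So
\[
\sum_k(k^4-\mu k^2)f_k\leq\langle\nabla_1\Psi^0,(H-E_0)\nabla_1\Psi^0\rangle
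=\tfrac12\langle\Psi^0,(\Delta_1V)\Psi^0\rangle\leq-\tfrac\lambda2\Delta v(0).
\]
By the Schwarz inequality,
$1-f_0\geq(\sum k^2f_k)^2/\sum k^4f_k\geq c\lambda$.
\end{proof}

\section{Conclusions}

At fixed weak coupling and in the thermodynamic limit, the ground state of the
gas (\ref{ham}) has a depletion of at least the order $(\rho a^3)^{1/2}$, but
its normal fraction is smaller than every power of $\rho a^3$. The particles
outside the condensate thus take part in the superflow, as the two-fluid model
predicts. Two questions remain open. One is whether the normal fraction is
exactly zero, which would presumably require ruling out crystalline order of
non-perturbatively small amplitude. The other is to prove the same statement
for dilute gases with strong potentials, such as hard spheres.

\end{document}
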